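\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{mathtools}

\title{A short local proof of endoscopic transfer for unitary Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rs}{\mathrm{rs}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rU}{\mathrm{U}}
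\newcommand{\tp}{{}^{\mathsf t}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
We prove that endoscopic transfer exists for $p$-adic unitary Lie algebras and that it commutes with the Fourier transform up to an explicit constant. The proof is local and works in every residue characteristic. Apart from textbook facts, it quotes only Weil's formula for the Fourier transform of a quadratic character and Harish-Chandra's local integrability theorem. Like Xiao's proof, it passes through the Jacquet--Rallis comparison. It needs neither the existence theorem for that comparison, nor germ expansions, nor the transfer between inner forms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a non-archimedean local field of characteristic zero. The following statement was formulated by Waldspurger \cite{Wa1,Wa2}.

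\begin{conjecture}\label{conj}
Let $H$ be an endoscopic group of a connected reductive $F$-group $G$, and write $\fh$, $\fg$ for their Lie algebras.

$\mathbf 1$. Every $f\in C_c^\infty(\fg)$ admits a transfer $f^H\in C_c^\infty(\fh)$.

$\mathbf 2$. For compatible Fourier transforms $\cF$ and $\cF^H$ there is a constant $c$ with this property: if $f^H$ is any transfer of $f$, then $\cF^Hf^H$ is a transfer of $c\,\cF f$.
\end{conjecture}

This is now a theorem. Waldspurger \cite{Wa2} reduced it, by a global argument, to the fundamental lemma, which was proved by Laumon and Ng\^o \cite{LN} for unitary groups and by Ng\^o \cite{Ngo} in general. Kazhdan and Varshavsky \cite{KV} proved a converse to this reduction. Over the real numbers, Chen and Luo \cite{CL} have given a local proof.

We are concerned with $G=\rU(W)$ and $H=\rU(W_a)\times\rU(W_b)$, where $W$ is a Hermitian space of dimension $n=a+b$ for a quadratic extension $E/F$, and $W_a,W_b$ are split. In this case the simplest proof we know of is that of Xiao \cite{Xi}, which avoids the fundamental lemma. It uses Zhang's theorems \cite{Zh} on the existence of the Jacquet--Rallis transfer and on its compatibility with Fourier transforms. It also uses germ expansions, regularized nilpotent orbital integrals, and Conjecture \ref{conj} for inner forms, which is taken from Waldspurger's global work. The later work of Beuzart-Plessis \cite{BP}, combined with \cite{Xi}, gives another route to the unitary fundamental lemma, but the way from there to Conjecture \ref{conj} is again \cite{Wa2}. We give a shorter proof with no global input (Theorem \ref{main}).

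\bigbreak

The proof is organized around one identity. For $f\in C_c^\infty(\fu(W))$, let $\Phi_{a,b}f$ be its $\kappa$-orbital integral, multiplied by the transfer factor and normalized as in \eqref{Phi}. This is a function of two monic polynomials $P_1,P_2$ of degrees $a,b$. In Lemma \ref{D} we define an operator $\cD_k$ on functions of a monic polynomial of degree $k$, using only the group $\GL_k$.

\begin{theorem}\label{key}
If $f\in C_c^\infty(\fu(W))$ has regular semisimple support, then $\Phi_{a,b}f$ is locally constant with compact support, and
\[
\Phi_{a,b}(\cF f)=c(W)\,(\cD_a\otimes\cD_b)(\Phi_{a,b}f),
\]
where $c(W)$ is the fourth root of unity \eqref{cW}.
\end{theorem}

For $b=0$ the theorem concerns stable orbital integrals. It therefore computes the Fourier transform on $\fg$ and on $\fh$ by the same operator, and inner forms need no separate treatment.

The plan of moving to $\gl(V)\times V\times V^*$ and applying parabolic descent there is Xiao's. He recovers a function on $\fu(W)$ from a function on $\fu(W)\times W$ by setting $w=0$, which leads to singular orbits. We integrate over $w$ instead. The transfer factor then becomes the quadratic character of a resultant, which is a bounded function of the Jacquet--Rallis invariants, and nothing has to be regularized. Moreover, we may start from functions supported on regular orbits, and for these the existence of a Jacquet--Rallis transfer is immediate. A duality argument at the end gives the existence of the endoscopic transfer, without descent to centralizers.

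\bigbreak

We quote two theorems: Weil's formula (Theorem \ref{weil}) and Harish-Chandra's theorem on local integrability (Theorem \ref{HC}). Neither compares two groups. We also use Witt's theorem, the classification of Hermitian spaces, the Weyl integration formula and the Iwasawa decomposition.

The compatibility of the Jacquet--Rallis transfer with Fourier transforms is proved here in full. The statement and the scheme of the induction are due to Zhang \cite[Theorem 4.17]{Zh}; for the constants, see also \cite{Ch,Xi}. The use of Weil's formula in such comparisons goes back to Jacquet \cite{Ja}, and the Weil representation behind it is the main tool of \cite{BP}. The principle that existence of transfer follows from a Fourier identity is Waldspurger's \cite[pp.~91--92]{Wa1}. Our resultant formula for the transfer factor is related to the descriptions in \cite{Ko} and \cite[Chapter X]{Wa3}.

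\bigbreak

Section \ref{secJR} treats the Jacquet--Rallis transfer. Section \ref{secendo} expresses endoscopic transfer in terms of characteristic polynomials. Section \ref{secres} proves the resultant identity, and Section \ref{secdesc} deduces Theorem \ref{key} from it. The main theorem is stated and proved in Section \ref{secmain}.

Throughout, $|\cdot|$ is the normalized absolute value of $F$, $\psi$ is a nontrivial additive character of $F$, and $\chi$ is the quadratic character of $F^\times$ attached to $E/F$. We set $\chi(0)=0$.

\section{The Jacquet--Rallis transfer}\label{secJR}

This section presents the comparison of \cite{JR} as an equality of measures on the space of invariants.

\subsection{Notation and measures}

Let $V$ be an $F$-vector space and $W$ a non-degenerate Hermitian space, both of dimension $n$. Hermitian forms are linear in the first variable. In each positive dimension there are two Hermitian spaces, distinguished by the sign
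\[
\epsilon(W)=\chi\bigl((-1)^{n(n-1)/2}\det W\bigr).
\]
The split space $W_k$, whose Gram matrix is antidiagonal with entries $1$, has $\epsilon(W_k)=1$.

As in \cite{Xi}, $\fu(W)$ denotes the space of self-adjoint endomorphisms of $W$. Multiplication by a nonzero element of $E$ of trace zero identifies it with the Lie algebra of $\rU(W)$. This only rescales the trace form.

Let $\fg$ be $\gl(V)$ or $\fu(W)$. Put
\[
\cF f(X)=\int_\fg f(Y)\,\psi(\tr XY)\,dY .
\]
All Fourier transforms are taken with self-dual measures. If $f$ also depends on vector variables, $\cF$ acts on $X$ alone.

Let $\cA_n$ be the affine space of monic polynomials of degree $n$ in $F[t]$, and let $\cA_n^\rs$ be the set of separable ones. For monic $P$, put $\Res(P,Q)=\prod_{P(x)=0}Q(x)$. Write $P_X\in\cA_n$ for the characteristic polynomial of $X\in\fg$, and set
\[
\fg_P=\{X\in\fg: P_X=P\},\qquad \fg^\rs=\{X\in\fg:P_X\in\cA_n^\rs\}.
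\]

Let $p:M\to N$ be a submersion of $F$-analytic manifolds, each carrying a measure with positive locally constant density. The fibres then carry quotient measures, for which Fubini's theorem holds. Since $p$ is locally a projection, we have:
\begin{itemize}
\item[(S)] Integration over the fibres maps $C_c^\infty(M)$ onto $C_c^\infty(p(M))$. It sends continuous functions of compact support to continuous functions.
\end{itemize}
For example, $X\mapsto P_X$ is a submersion on $\fg^\rs$. For $P\in\cA_n^\rs$, integrals over $\fg_P$ are always taken with the quotient measure.

\subsection{General linear case}

Let $\cB_n$ be the space of pairs $(P,Q)$ with $P\in\cA_n$, $Q\in F[t]$ and $\deg Q<n$. Expand
\[
Q/P=\sum_{i\ge0}b_i\,t^{-i-1}.
\]
For fixed $P$, the numbers $b_0,\dots,b_{n-1}$ are linear coordinates for $Q$, and $b_0$ is the coefficient of $t^{n-1}$ in $Q$. If $P$ is separable, then $b_i=\sum_{P(x)=0}x^iQ(x)/P'(x)$, and Vandermonde's determinant gives
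\begin{equation}\label{hankel}
\det(b_{i+j})_{0\le i,j<n}=(-1)^{n(n-1)/2}\Res(P,Q).
\end{equation}

The \emph{invariants} $(P,Q)\in\cB_n$ of $(X,v,v^*)\in\gl(V)\times V\times V^*$ are defined by
\[
P=P_X,\qquad Q/P=v^*(t-X)^{-1}v,
\]
so that $b_i=v^*X^iv$. Fix a generator $\Omega$ of $\bigwedge^nV$ and put
\[
\omega(X,v)=\chi\bigl(v\wedge Xv\wedge\dots\wedge X^{n-1}v/\Omega\bigr).
\]
This is $\pm1$ if $v$ is cyclic for $X$, and $0$ otherwise. It satisfies $\omega(gXg^{-1},gv)=\chi(\det g)\,\omega(X,v)$.

When $V=F^n$ we take the standard $\Omega$ and view $V^*$ as the space of rows. The matrix $(b_{i+j})$ is then the product of the matrix with rows $v^*X^i$ and the matrix with columns $X^jv$. So for separable $P$,
\begin{equation}\label{hankelGL}
\omega(X,v)\,\omega(\tp X,\tp v^*)=\chi(-1)^{n(n-1)/2}\chi(\Res(P,Q)).
\end{equation}

\subsection{Unitary case}

The invariants of $(X,w)\in\fu(W)\times W$ are defined by
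\[
P=P_X,\qquad Q/P=\langle(t-X)^{-1}w,w\rangle,
\]
so that $b_i=\langle X^iw,w\rangle\in F$. Now $(b_{i+j})$ is the Gram matrix of $w,Xw,\dots,X^{n-1}w$. Let $P$ be separable. By \eqref{hankel}, $w$ is cyclic if and only if $\Res(P,Q)\ne0$, and in that case
\begin{equation}\label{hankelU}
\chi(\Res(P,Q))=\epsilon(W).
\end{equation}

\subsection{The transfer}

Let $\xi\in C_c^\infty(\fu(W)\times W)$ and $\phi\in C_c^\infty(\gl(V)\times V\times V^*)$. Under an integral sign, $(P,Q)$ denotes the invariants of the variable of integration.

\begin{definition}
We say that $\xi$ and $\phi$ match, and write $\xi\sim\phi$, if for every locally constant function $h$ on $\cB_n$,
\begin{equation}\label{match}
\int\xi(X,w)\,h(P,Q)\,dX\,dw=\int\phi(X,v,v^*)\,\omega(X,v)\,h(P,Q)\,dX\,dv\,dv^* .
\end{equation}
\end{definition}

A change of $\Omega$, or of the Haar measures in \eqref{match}, amounts to multiplying $\xi$ by a nonzero constant. The results of this section therefore hold for all such choices.

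\begin{lemma}\label{slice}
Each of the following conditions is equivalent to $\xi\sim\phi$.

\textup{(a)} For every $P\in\cA_n^\rs$ and every $h$, \eqref{match} holds with $X$ integrated over $\fu(W)_P$ and $\gl(V)_P$.

\textup{(b)} \textup{(}For $n\ge1$.\textup{)} For every $r\in F^\times$ and every $h$, \eqref{match} holds with the vector variables integrated over the quadrics $\Sigma_r=\{\langle w,w\rangle=r\}$ and $\Sigma_r'=\{v^*v=r\}$, with their quotient measures.
\end{lemma}

\begin{proof}
Each condition implies \eqref{match} by Fubini's theorem. For the converse, note that $P$ and $r=b_0$ are functions on $\cB_n$. We may multiply $h$ by the characteristic function of a small neighbourhood of a given $P$ or $r$. It thus suffices to know that the restricted integrals are continuous in $P$, respectively $r$.

By (S), this holds if the integral over the remaining variables is continuous in $X\in\fg^\rs$, respectively in the vector variables where $b_0\ne0$. The only discontinuous factor is $\omega$, which is bounded and is locally constant on the open set of cyclic pairs. For $X\in\gl(V)^\rs$ almost every $v$ is cyclic, and a vector $v\ne0$ is cyclic for almost every $X$. Dominated convergence gives the continuity.
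\end{proof}

Call a point of either space \emph{strongly regular} if $P$ is separable and $\Res(P,Q)\neq0$.

\begin{lemma}\label{easy}
If $\xi$ has strongly regular support, it matches some $\phi$ with strongly regular support.
\end{lemma}

\begin{proof}
On both strongly regular sets the map to $\cB_n$ is a submersion. Indeed, $X\mapsto P_X$ is one, and $Q$ is a unit of $F[t]/P$. For $s\in F[t]/P$, replacing $w$ by $s(X)w$ multiplies this unit by $s^2$, and replacing $v$ by $s(X)v$ multiplies it by $s$.

On the linear side every $(P,Q)$ occurs. To see this, take a companion matrix $X$ and a cyclic vector $v$; then $v^*\mapsto(b_0,\dots,b_{n-1})$ is bijective. By (S), some $\phi_0$ with strongly regular support has the same fibre integrals as $\xi$. Take $\phi=\omega\phi_0$.
\end{proof}

\subsection{Fourier transforms}

Let $\cF_2$ be the Fourier transform in the vector variables. On $W$ its kernel is $\psi(\tr_{E/F}\langle w_1,w_2\rangle)$, and on $V\times V^*$ its kernel is $\psi(v_1^*v_2+v_2^*v_1)$.

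\begin{theorem}[Weil's formula \cite{We}, {\cite[\S1]{JL}}]\label{weil}
Let $\gamma=\gamma(\psi)$ be the Weil index of the norm form of $E/F$. Then $\gamma^2=\chi(-1)$, and $\gamma(\psi(r\,\cdot))=\chi(r)\gamma$ for $r\in F^\times$. For $\eta\in C_c^\infty(W)$ and invertible $Z\in\fu(W)$,
\[
\int_W\cF_2\eta(w)\,\psi(\langle Zw,w\rangle)\,dw
=\gamma^n\chi(\det W)\frac{\chi(\det Z)}{|\det Z|}\int_W\eta(w)\,\psi(-\langle Z^{-1}w,w\rangle)\,dw .
\]
\end{theorem}

The formula reduces to the case of the norm form on diagonalizing the Hermitian form $\langle Z^{-1}\cdot,\cdot\rangle$, whose self-dual measure is $|\det Z|^{-1}dw$.

\begin{proposition}\label{F2}
If $\xi\sim\phi$, then $\cF_2\xi\sim\gamma^{-n}\chi(\det W)\,\cF_2\phi$.
\end{proposition}

\begin{proof}
Fix $P\in\cA_n^\rs$. For $s=\sum_{i<n}s_it^i\in F[t]/P$ put
\begin{align*}
I(\xi,s)&=\int_{\fu(W)_P}\int\xi(X,w)\,\psi(\langle s(X)w,w\rangle)\,dw\,dX,\\
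I(\phi,s)&=\int_{\gl(V)_P}\iint\phi(X,v,v^*)\,\omega(X,v)\,\psi(v^*s(X)v)\,dv\,dv^*\,dX .
\end{align*}
These are the two sides of Lemma \ref{slice}(a) for $h=\psi(\sum s_ib_i)$. On a compact set, every locally constant function of $Q$ is a linear combination of these characters. So condition (a) at $P$ says that $I(\xi,s)=I(\phi,s)$ for all $s$. By continuity it is enough to consider invertible $s$.

Let $s$ be invertible and put $Z=s(X)$. On both sides $\det Z$ equals $\rho=\Res(P,s)$. Weil's formula gives
\[
I(\cF_2\xi,s)=\gamma^n\chi(\det W)\,\chi(\rho)|\rho|^{-1}\,I(\xi,-s^{-1}).
\]
On the linear side, Fourier inversion gives
\[
\int\cF_2\phi(X,v,v^*)\,\psi(v^*Zv)\,dv^*=\int\phi(X,-Zv,u^*)\,\psi(u^*v)\,du^* .
\]
Multiply by $\omega(X,v)$, integrate over $v$ and $X$, and substitute $u=-Zv$. Since $Z$ commutes with $X$, we have $\omega(X,v)=\chi(-1)^n\chi(\rho)\,\omega(X,u)$. Hence
\[
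I(\cF_2\phi,s)=\chi(-1)^n\chi(\rho)|\rho|^{-1}\,I(\phi,-s^{-1}).
\]
The proposition follows because $\chi(-1)\gamma=\gamma^{-1}$.
\end{proof}

Define
\begin{equation}\label{cW}
c(W)=\gamma^{-n(n-1)/2}\chi(\det W)^{n-1}.
\end{equation}

\begin{theorem}[Fourier Transform]\label{F1}
If $\xi\sim\phi$, then $\cF\xi\sim c(W)\,\cF\phi$.
\end{theorem}

\begin{proof}
We use induction on $n$. For $n=0$ there is nothing to prove. For $n=1$, neither $Q$ nor $\omega$ depends on $X\in F$. By Lemma \ref{slice}(a), matching is a linear condition on the pair $(\xi(X,\cdot),\phi(X,\cdot))$, the same for every $X$. The Fourier transform in $X$ forms finite linear combinations of these pairs, so it preserves the condition.

Let $n\ge2$. We fix $r\in F^\times$ and verify Lemma \ref{slice}(b) at $r$.

\emph{Fixing the vectors.} The quadric $\Sigma_r$ is nonempty because $n\ge2$, and it is a single $\rU(W)$-orbit by Witt's theorem. Likewise $\Sigma'_r$ is a single $\GL(V)$-orbit. Choose base points $w_0$ and $(v_0,v_0^*)$. Choose a compact open set $C\subset\Sigma_r$ such that $\xi(\cdot,w)=0$ for $w\in\Sigma_r\setminus C$. Then $\cF\xi$ has the same property. By (S) there is $\beta\in C_c^\infty(\rU(W))$ such that $g\mapsto gw_0$ carries $\beta(g)\,dg$ to the measure of $\Sigma_r$ restricted to $C$. Choose $\beta'\in C_c^\infty(\GL(V))$ for $\phi$ in the same way, and put
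\begin{align*}
\xi_r(X)&=\int\xi(gXg^{-1},gw_0)\,\beta(g)\,dg,\\
\phi_r(X)&=\int\phi(gXg^{-1},gv_0,v_0^*g^{-1})\,\chi(\det g)\,\beta'(g)\,dg .
\end{align*}
These functions are locally constant with compact support. Condition (b) at $r$ becomes
\begin{equation}\label{fixed}
\int_{\fu(W)}\xi_r(X)\,h(P,Q)\,dX=\int_{\gl(V)}\phi_r(X)\,\omega(X,v_0)\,h(P,Q)\,dX\quad\text{for all }h,
\end{equation}
where the invariants are those of $(X,w_0)$ and $(X,v_0,v_0^*)$. With the same $\beta,\beta'$ we have $(\cF\xi)_r=\cF(\xi_r)$ and $(\cF\phi)_r=\cF(\phi_r)$. So we must deduce from \eqref{fixed} the same relation for $\cF(\xi_r)$ and $c(W)\cF(\phi_r)$.

\emph{Lowering the dimension.} Write $W=W^\flat\oplus Ew_0$ with $W^\flat=w_0^\perp$, and $V=V^\flat\oplus Fv_0$ with $V^\flat=\ker v_0^*$. In these decompositions
\[
X=\begin{pmatrix}X^\flat&u\\ r^{-1}\langle\cdot,u\rangle&d\end{pmatrix},
\qquad\text{respectively}\qquad
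X=\begin{pmatrix}X^\flat&u\\ r^{-1}u^*&d\end{pmatrix}.
\]
Here $d\in F$, while $(X^\flat,u)$ and $(X^\flat,u,u^*)$ run over the two spaces of our comparison in dimension $n-1$. Let $(P^\flat,Q^\flat)$ be their invariants. On both sides, the Schur complement formula and Cramer's rule give
\[
P=(t-d)P^\flat-r^{-1}Q^\flat,\qquad Q=rP^\flat .
\]
By Euclidean division, $(d,P^\flat,Q^\flat)\mapsto(P,Q)$ is a homeomorphism from $F\times\cB_{n-1}$ onto the hyperplane $b_0=r$ of $\cB_n$. Also $\omega(X,v_0)=\omega(X^\flat,u)$ if $\Omega=v_0\wedge\Omega^\flat$, because $X^{i+1}v_0\equiv(X^\flat)^iu$ modulo the span of $v_0,\dots,X^iv_0$. Therefore \eqref{fixed} says exactly this: for every fixed $d$, the functions $\xi_r$ and $\phi_r$ match in dimension $n-1$, for Haar measures independent of $d$.

Finally,
\[
\tr(X_1X_2)=d_1d_2+\tr(X_1^\flat X_2^\flat)+r^{-1}B,
\]
where $B=\tr_{E/F}\langle u_1,u_2\rangle$, respectively $B=u_1^*u_2+u_2^*u_1$. So $\cF$ is the composite of three transforms: the Fourier transform in $d$, the transform $\cF$ in dimension $n-1$, and the transform $\cF_2$ in dimension $n-1$ for the character $\psi(r^{-1}\cdot)$. The first preserves \eqref{fixed} by linearity. The other two preserve it up to constants, by induction and by Proposition \ref{F2}. Since $\det W=r\det W^\flat$, the product of the constants is
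\[
c(W^\flat)\,(\chi(r)\gamma)^{-(n-1)}\chi(\det W^\flat)=\gamma^{-n(n-1)/2}\chi(r\det W^\flat)^{n-1}=c(W).\qedhere
\]
\end{proof}

\section{Endoscopic transfer}\label{secendo}

We rewrite the definition of transfer in terms of integrals over the fibres $\fg_P$.

\subsection{Stable conjugacy classes}

Let $G$ be $\GL(V)$ or $\rU(W)$, and let $P\in\cA_n^\rs$. If $\fg_P$ is nonempty, it is a stable conjugacy class, and it is a finite union of conjugacy classes.

The centralizer $T$ of $X\in\fg_P$ is $(F[t]/P)^\times$, respectively the group of norm one elements of $E[t]/P$. Give $T$ the Haar measure attached to the self-dual measure on $\mathfrak t=F[X]\cong F[t]/P$ for the trace form. This measure depends only on $P$ and is multiplicative for factorizations $P=P_1P_2$. Matching tori thus have matching measures, as the definition of transfer requires. Put $\Orb(f,X)=\int_{G/T}f(gXg^{-1})\,d\bar g$.

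Up to constants independent of $T$, the conjugation map $G/T\times\mathfrak t\to\fg$ has Jacobian $|\disc P|$, and the map $\mathfrak t\to\cA_n$ has Jacobian $|\disc P|^{1/2}$. So for a suitable Haar measure on $G$, the Weyl integration formula reads
\begin{equation}\label{weyl}
\int_{\fg_P}f(X)\,dX=|\disc P|^{1/2}\sum_{X\in\fg_P/G}\Orb(f,X).
\end{equation}
We use these Haar measures. Other choices multiply transfers by a constant and do not affect the main theorem.

\begin{lemma}\label{onto}
The map $\fu(W_k)^\rs\to\cA_k^\rs$ is surjective.
\end{lemma}

\begin{proof}
On $E[t]/P$, let $\langle x,y\rangle$ be the coefficient of $t^{-1}$ in the expansion of $x\bar y/P$ at infinity. Multiplication by $t$ is self-adjoint and has characteristic polynomial $P$. The Gram matrix of $1,t,\dots,t^{k-1}$ is the matrix in \eqref{hankel} for $Q=1$. So the form is non-degenerate with $\epsilon=1$.
\end{proof}

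\subsection{The transfer for unitary Lie algebras}

Let $n=a+b$, $\fg=\fu(W)$ and $\fh=\fu(W_a)\times\fu(W_b)$. Put
\[
\cA_{a,b}=\{(P_1,P_2)\in\cA_a\times\cA_b: P_1P_2\text{ is separable}\}.
\]
This is an open subset of $\cA_a^\rs\times\cA_b^\rs$. Let $Y=(Y_1,Y_2)\in\fh$ have characteristic polynomials $(P_1,P_2)$. It is called $G$-regular if $(P_1,P_2)\in\cA_{a,b}$, and then the elements of $\fg$ matching it are those of $\fg_{P_1P_2}$. For such an element $X$, the space $W$ is the orthogonal sum of $\ker P_1(X)$ and $\ker P_2(X)$. The transfer factor is
\[
\Delta(Y,X)=\epsilon(\ker P_2(X))\,\chi(R)\,|R|,\qquad R=\Res(P_1,P_2).
\]

This is the factor used in \cite[\S3.3]{Xi}, where the first sign is written $\kappa(\mathrm{inv}(X,Y_1\oplus Y_2))$. That sign has one factor $-1$ for each irreducible $p\mid P_2$ such that the Hermitian spaces $\ker p(X)$ and $\ker p(Y_2)$ are not isomorphic. Determinants multiply in orthogonal sums, so it equals $\chi(\det\ker P_2(X))\,\chi(\det W_b)=\epsilon(\ker P_2(X))$.

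\begin{definition}
A function $f^H\in C_c^\infty(\fh)$ is a transfer of $f\in C_c^\infty(\fg)$ if, for every $G$-regular $Y$, its stable orbital integral satisfies
\[
\Orb^{\st}(f^H,Y)=\sum_{X\in\fg_{P_1P_2}/G}\Delta(Y,X)\Orb(f,X).
\]
\end{definition}

The right side is $\Delta(Y,X)\Orb^\kappa(f,X)$ if some $X$ matches $Y$, and it is zero otherwise. Define functions on $\cA_{a,b}$ and on $\cA_a^\rs\times\cA_b^\rs$, respectively, by
\begin{align}
\Phi_{a,b}f(P_1,P_2)&=\chi(\Res(P_1,P_2))\int_{\fg_{P_1P_2}}f(X)\,\epsilon(\ker P_2(X))\,dX,\label{Phi}\\
\Phi^\st f^H(P_1,P_2)&=\int_{\fu(W_a)_{P_1}\times\fu(W_b)_{P_2}}f^H(Y)\,dY.\notag
\end{align}
Thus $\Phi^\st=\Phi_{a,0}\otimes\Phi_{b,0}$. Since $\disc(P_1P_2)=R^2\disc P_1\disc P_2$, formula \eqref{weyl} shows that
\begin{equation}\label{crit}
f^H\text{ is a transfer of }f\iff\Phi^\st f^H=\Phi_{a,b}f\ \text{ on }\cA_{a,b}.
\end{equation}

\subsection{Local integrability}

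The following result is used only in Section \ref{secmain}.

\begin{theorem}[Harish-Chandra {\cite[Theorem 4.4]{HC}}]\label{HC}
Let $G$ be a connected reductive group over $F$ with Lie algebra $\fg$. Let $D$ be an invariant distribution on $\fg$, supported in the closure of $\mathrm{Ad}(G(F))L$ for some compact set $L\subset\fg$. Then the distribution $f\mapsto D(\cF f)$ is given by a locally integrable function.
\end{theorem}

In particular, the theorem applies to regular semisimple orbital integrals.

\section{Resultant identity}\label{secres}

Fix $(P_1,P_2)\in\cA_{a,b}$ and put $P=P_1P_2$. We compute the function $\chi(\Res(P_2,Q))$ on each side of the Jacquet--Rallis comparison. From now on $V=F^n=F^a\oplus F^b$.

\subsection{The resultant in the general linear case}

\begin{lemma}\label{resGL}
Let
\[
X=\begin{pmatrix}X_1&0\\N&X_2\end{pmatrix},\qquad v=\begin{pmatrix}v_1\\v_2\end{pmatrix},\qquad v^*=(v_1^*,v_2^*),
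\]
with $P_{X_i}=P_i$ and $v$ cyclic for $X$. Then
\[
\omega(X,v)\,\chi(\Res(P_2,Q))=\chi(-1)^{b(b-1)/2}\,\omega(X_1,v_1)\,\omega(\tp X_2,\tp v_2^*).
\]
\end{lemma}

\begin{proof}
We have $P_1(X)v=\binom0y$ for some $y\in F^b$. The vectors $X^iv$ for $i<a$, followed by the vectors $X^jP_1(X)v$ for $j<b$, are obtained from $v,\dots,X^{n-1}v$ by a unitriangular matrix. Hence
\[
\omega(X,v)=\omega(X_1,v_1)\,\omega(X_2,y),
\]
and in particular $\omega(X_2,y)=\pm1$. Modulo polynomials in $t$,
\[
v_2^*(t-X_2)^{-1}y=v^*(t-X)^{-1}P_1(X)v\equiv P_1\cdot Q/P=Q/P_2 .
\]
So $(X_2,y,v_2^*)$ has invariants $(P_2,\,Q\bmod P_2)$, and \eqref{hankelGL} gives
\[
\chi(\Res(P_2,Q))=\chi(-1)^{b(b-1)/2}\,\omega(X_2,y)\,\omega(\tp X_2,\tp v_2^*).
\]
Multiply this by the formula for $\omega(X,v)$.
\end{proof}

\subsection{The resultant in the unitary case}

\begin{lemma}\label{resU}
If $X\in\fu(W)_P$ and $w$ is cyclic for $X$, then
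\[
\chi(\Res(P_2,Q))=\chi(-1)^{ab}\,\chi(\Res(P_1,P_2))\,\epsilon(\ker P_2(X)).
\]
\end{lemma}

\begin{proof}
Write $w=w_1+w_2$ with $w_i\in\ker P_i(X)$. Each $w_i$ is cyclic in its summand; let $(P_i,Q_i)$ be the invariants there. The summands are orthogonal, so $Q=Q_1P_2+Q_2P_1$. Hence
\[
\Res(P_2,Q)=\Res(P_2,P_1)\Res(P_2,Q_2).
\]
Now use $\Res(P_2,P_1)=(-1)^{ab}\Res(P_1,P_2)$, and apply \eqref{hankelU} to $\ker P_2(X)$.
\end{proof}

\subsection{Comparison of the two sides}

\begin{proposition}\label{resid}
Let $\xi\sim\phi$ and put $f(X)=\int_W\xi(X,w)\,dw$. Then
\[
\Phi_{a,b}f(P_1,P_2)=\chi(-1)^{ab}\int_{(\gl_n)_P}\iint\phi(X,v,v^*)\,\omega(X,v)\,\chi(\Res(P_2,Q))\,dv\,dv^*\,dX .
\]
\end{proposition}

\begin{proof}
Lemma \ref{slice}(a) at $P$ is an equality of two finite measures of compact support in the variable $Q$. It therefore holds for every bounded Borel function $h$. Take $h=\chi(\Res(P_2,Q))$. On the unitary side almost every $w$ is cyclic, so Lemma \ref{resU} applies.
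\end{proof}

This identity takes the place of the nilpotent identity \cite[Theorem 1.2]{Xi}.

\section{Parabolic descent}\label{secdesc}

By Lemma \ref{resGL}, the weight in Proposition \ref{resid} splits into two factors, each involving one matrix and one vector. We first study the integral attached to a single factor.

\subsection{The operator $\cD_k$}

For $\alpha\in C_c^\infty(\gl_k\times F^k)$ and $P\in\cA_k^\rs$, put
\[
M_k\alpha(P)=\int_{(\gl_k)_P}\int_{F^k}\alpha(X,v)\,\omega(X,v)\,dv\,dX .
\]
Let $\mathcal U_k$ be the open set of pairs $(X,v)$ with $X\in\gl_k^\rs$ and $v$ cyclic.

\begin{lemma}\label{D}
The map $M_k$ sends $C_c^\infty(\mathcal U_k)$ onto $C_c^\infty(\cA_k^\rs)$. There is a unique linear map $\cD_k$, from $C_c^\infty(\cA_k^\rs)$ to functions on $\cA_k^\rs$, such that
\[
M_k(\cF\alpha)=\cD_k(M_k\alpha)\qquad\text{for all }\alpha\in C_c^\infty(\mathcal U_k).
\]
\end{lemma}

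\begin{proof}
The map $(X,v)\mapsto(g,P_X)$, where $g$ has columns $v,Xv,\dots,X^{k-1}v$, is an isomorphism $\mathcal U_k\to\GL_k(F)\times\cA_k^\rs$. Its inverse sends $(g,P)$ to the $g$-translate of the pair formed by the companion matrix of $P$ and the first basis vector. In these coordinates $\GL_k(F)$ acts by left translation, and $\omega=\chi(\det g)$. The action of $g$ scales $dX\,dv$ by $|\det g|$, so this measure is $j(P)\,|\det g|\,dg\,dP$ for a locally constant function $j>0$.

Put $\nu(g)=\chi(\det g)|\det g|$. The space $C_c^\infty(\mathcal U_k)$ is spanned by the functions $\beta\otimes\theta$ with $\beta\in C_c^\infty(\GL_k(F))$ and $\theta\in C_c^\infty(\cA_k^\rs)$, and
\[
M_k(\beta\otimes\theta)=\Bigl(\int\beta\nu\,dg\Bigr)\,j\theta .
\]
This proves the first assertion and the uniqueness of $\cD_k$.

Translating any $\alpha\in C_c^\infty(\gl_k\times F^k)$ by $g$ multiplies $M_k\alpha$ by $\nu(g)$, and $\cF$ commutes with this translation. So for fixed $\theta$ and $P$, the linear form $\beta\mapsto M_k\cF(\beta\otimes\theta)(P)$ transforms by $\nu$ under left translation. By the uniqueness of Haar measure, it is a multiple of $\int\beta\nu\,dg$. Choose $\beta_0$ with $\int\beta_0\nu\,dg=1$. Then $\cD_k\theta=M_k\cF(\beta_0\otimes j^{-1}\theta)$ has the required property.
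\end{proof}

For $k=0$ all the spaces are points, and $M_0$ and $\cD_0$ are the identity.

\subsection{Descent of functions}

Let $K=\GL_n(O_F)$. For $\phi\in C_c^\infty(\gl_n\times V\times V^*)$ put
\[
\phi_K(X,v,v^*)=\int_K\phi(kXk^{-1},kv,v^*k^{-1})\,\chi(\det k)\,dk .
\]
Define $\phi^{a,b}\in C_c^\infty(\gl_a\times F^a)\otimes C_c^\infty(\gl_b\times F^b)$ by
\[
\phi^{a,b}(X_1,v_1;X_2,v_2)=\iiint\phi_K\left(\begin{pmatrix}X_1&0\\N&\tp X_2\end{pmatrix},\begin{pmatrix}v_1\\z\end{pmatrix},(z^*,\tp v_2)\right)dN\,dz\,dz^* .
\]

\begin{lemma}\label{descent}
\textup{(1)} We have $(\cF\phi)^{a,b}=(\cF\otimes\cF)\phi^{a,b}$.

\textup{(2)} If $\phi$ has strongly regular support, then $\phi^{a,b}\in C_c^\infty(\mathcal U_a)\otimes C_c^\infty(\mathcal U_b)$, and $(M_a\otimes M_b)\phi^{a,b}$ vanishes outside $\cA_{a,b}$.

\textup{(3)} There is a constant $\lambda\ne0$ such that, whenever $\xi\sim\phi$ and $f=\int_W\xi\,dw$,
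\[
\Phi_{a,b}f=\lambda\,(M_a\otimes M_b)\phi^{a,b}\qquad\text{on }\cA_{a,b}.
\]
\end{lemma}

\begin{proof}
(1) The transform $\cF$ commutes with averaging over $K$, with integration over $z$ and $z^*$, and with transposition. Under the trace form, the orthogonal complement of the space of blocks $N$ is the space of block lower triangular matrices. By Fourier inversion, integrating $\cF\phi_K$ over $N$ therefore amounts to restricting $\phi_K$ to these matrices, integrating over their lower left block, and taking the Fourier transform in the two diagonal blocks.

(2) Suppose that $\phi^{a,b}(X_1,v_1;X_2,v_2)\neq0$. Then some point $(X,v,v^*)$ in the defining integral is strongly regular. So $P_{X_1}P_{X_2}$ is separable. By \eqref{hankelGL}, $v$ is cyclic for $X$ and $\tp v^*$ is cyclic for $\tp X$. The pair $(X_1,v_1)$ is a quotient of $(X,v)$, and $(X_2,v_2)$ is a quotient of $(\tp X,\tp v^*)$. Hence $v_1$ and $v_2$ are cyclic.

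(3) For an integrable function $J$ on $(\gl_n)_{P_1P_2}$, the usual descent formula is
\[
\int_{(\gl_n)_{P_1P_2}}J\,dX=\lambda_0\int_{(\gl_a)_{P_1}\times(\gl_b)_{P_2}}\iint J\left(k\begin{pmatrix}X_1&0\\N&X_2\end{pmatrix}k^{-1}\right)dk\,dN\,dX_1\,dX_2,
\]
where $\lambda_0>0$ depends only on the Haar measures. To obtain it, write the left side as an orbital integral by \eqref{weyl} and use the Iwasawa decomposition. Conjugation by the unipotent radical leads to the change of variables $N\mapsto NX_1-X_2N$. Its Jacobian $|\Res(P_1,P_2)|$ cancels the ratio of the discriminant factors in \eqref{weyl}.

Take for $J$ the inner double integral in Proposition \ref{resid}. The integration over $K$ replaces $\phi$ by $\phi_K$. For almost every $v$, Lemma \ref{resGL} replaces the weight by $\chi(-1)^{b(b-1)/2}\omega(X_1,v_1)\,\omega(\tp X_2,\tp v_2^*)$, which does not involve $N$, $v_2$ or $v_1^*$. Integrating out these three variables gives $\phi^{a,b}(X_1,v_1;\tp X_2,\tp v_2^*)$. Transposition preserves $(\gl_b)_{P_2}$ and its measure. So (3) holds with $\lambda=\chi(-1)^{ab+b(b-1)/2}\lambda_0$.
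\end{proof}

In Theorem \ref{key}, the function $\Phi_{a,b}f$ is extended by zero to $\cA_a^\rs\times\cA_b^\rs$, and the identity is asserted on $\cA_{a,b}$.

\begin{proof}[Proof of Theorem \ref{key}]
The strongly regular set is open in $\fu(W)\times W$ and projects onto $\fu(W)^\rs$. By (S), we can write $f=\int_W\xi\,dw$, where $\xi$ has strongly regular support. Lemma \ref{easy} gives $\phi$ with strongly regular support such that $\xi\sim\phi$. By Lemma \ref{descent}(2) and (3),
\[
\Phi_{a,b}f=\lambda\,(M_a\otimes M_b)\phi^{a,b}\qquad\text{on all of }\cA_a^\rs\times\cA_b^\rs .
\]
By Lemma \ref{D}, this function is locally constant with compact support.

Now $\cF f=\int_W\cF\xi\,dw$, and $\cF\xi\sim c(W)\cF\phi$ by Theorem \ref{F1}. Lemmas \ref{descent} and \ref{D} give, on $\cA_{a,b}$,
\begin{align*}
\Phi_{a,b}(\cF f)&=c(W)\,\lambda\,(M_a\cF\otimes M_b\cF)\phi^{a,b}\\
&=c(W)\,\lambda\,(\cD_aM_a\otimes\cD_bM_b)\phi^{a,b}
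=c(W)\,(\cD_a\otimes\cD_b)(\Phi_{a,b}f).\qedhere
\end{align*}
\end{proof}

\section{Proof of the main theorem}\label{secmain}

\begin{theorem}[Main Theorem]\label{main}
Let $E/F$ be a quadratic extension of non-archimedean local fields of characteristic zero, and let $W$ be any Hermitian space of dimension $n=a+b$. Let $G=\rU(W)$ and $H=\rU(W_a)\times\rU(W_b)$. Let $\cF$ and $\cF^H$ be the Fourier transforms on $\fg$ and $\fh$ with kernel $\psi(\tr XY)$.

\textup{(1)} Every $f\in C_c^\infty(\fg)$ has a transfer $f^H\in C_c^\infty(\fh)$.

\textup{(2)} If $f^H$ is any transfer of $f$, then $\cF^Hf^H$ is a transfer of $c\,\cF f$, where
\[
c=\frac{c(W_a)\,c(W_b)}{c(W)}=\gamma^{ab}\chi(\det W)^{n-1}\chi(\det W_a)^{a-1}\chi(\det W_b)^{b-1}.
\]
\end{theorem}

\begin{proof}
For a compact open set $C\subset\cA_n$, put
\[
f_C(X)=1_C(P_X)\,f(X),\qquad f^H_C(Y)=1_C(P_{Y_1}P_{Y_2})\,f^H(Y).
\]
By \eqref{crit}, if $f^H$ is a transfer of $f$, then $f_C^H$ is a transfer of $f_C$.

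We begin with (2). Let $f^H$ be a transfer of $f$, and let $C\subset\cA_n^\rs$. Then $f_C$ and $f^H_C$ have regular semisimple support. The equality $\Phi^\st f^H_C=\Phi_{a,b}f_C$ holds on all of $\cA_a^\rs\times\cA_b^\rs$, since both sides vanish outside $\cA_{a,b}$. Apply Theorem \ref{key} to $W_a$ and $W_b$ with the decompositions $a+0$ and $b+0$, and then to $W$ with the decomposition $a+b$. On $\cA_{a,b}$ we get
\begin{equation}\label{cut}
\Phi^\st(\cF^Hf^H_C)=c(W_a)c(W_b)\,(\cD_a\otimes\cD_b)(\Phi^\st f^H_C)=c\,\Phi_{a,b}(\cF f_C).
\end{equation}

Fix a point of $\cA_{a,b}$. By Theorem \ref{HC}, the values of the outer terms of \eqref{cut} at this point are the integrals of $f_C^H$ and $f_C$ against two locally integrable functions that do not depend on $C$. Let $C$ run through an increasing sequence exhausting $\cA_n^\rs$. Then $f_C\to f$ and $f^H_C\to f^H$ almost everywhere, with $|f_C|\le|f|$ and $|f_C^H|\le|f^H|$. Dominated convergence gives $\Phi^\st(\cF^Hf^H)=c\,\Phi_{a,b}(\cF f)$. This proves (2).

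For (1), let $\cT\subset C_c^\infty(\fg)$ be the subspace of functions that have a transfer. It has the following properties.
\begin{itemize}
\item It contains $f-f\circ\mathrm{Ad}(g)$ for all $f$ and $g$, since this function has transfer $0$.
\item It contains $C_c^\infty(\fg^\rs)$. Indeed, for $f$ in this space, $\Phi_{a,b}f$ lies in $C_c^\infty(\cA_a^\rs\times\cA_b^\rs)$ by Theorem \ref{key}. It is then of the form $\Phi^\st f^H$ by (S) and Lemma \ref{onto}.
\item It is stable under $f\mapsto f_C$ for every compact open $C\subset\cA_n$.
\item It is stable under $\cF$, by (2).
\end{itemize}
Let $D$ be a linear form on $C_c^\infty(\fg)$ that vanishes on $\cT$. It suffices to prove that $D=0$.

Fix a compact open set $C\subset\cA_n$ and put $D_C(f)=D(f_C)$. Then $D_C$ also vanishes on $\cT$, so it is an invariant distribution. It is supported in the open and closed set $\{X:P_X\in C\}$. Let $\mathfrak t_1,\dots,\mathfrak t_m$ represent the conjugacy classes of Cartan subalgebras of $\fg$, and put
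\[
L=\bigcup_i\{X\in\mathfrak t_i:P_X\in C\}.
\]
This set is compact, because the eigenvalues of its elements are bounded. Since $\fg^\rs$ is dense in $\fg$, the support of $D_C$ lies in the closure of $\mathrm{Ad}(G)L$.

By Theorem \ref{HC}, the distribution $D_C\circ\cF$ is a locally integrable function. It vanishes on $\cT$, hence on $C_c^\infty(\fg^\rs)$. The complement of $\fg^\rs$ has measure zero, so $D_C\circ\cF=0$, and therefore $D_C=0$. Every $f\in C_c^\infty(\fg)$ equals $f_C$ for large $C$. Hence $D=0$.
\end{proof}

\begin{remark}
The constant $c$ is the quotient of the Weil indices of $\frac12\tr(X^2)$ on $\fg$ and on $\fh$, as one sees in orthogonal bases. It equals $1$ when $E/F$ and $\psi$ are unramified and $W$ is split. In \cite{Xi} a constant appears in Conjecture 1.1 and Theorem 3.5 but is not displayed in Theorem 6.1, where it has to be understood. Indeed, $\cF^2f(X)=f(-X)$ and $\Delta(-Y,-X)=\chi(-1)^{ab}\Delta(Y,X)$, so any constant for which (2) holds satisfies $c^2=\chi(-1)^{ab}$.
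\end{remark}

\begin{remark}
The case $b=0$ of Theorem \ref{main}, with $W$ non-split, is the transfer between inner forms, and there $c=(-1)^{n-1}$. This case is an input in \cite{Xi}; here it is part of the conclusion.
\end{remark}

\end{document}
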